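\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{a4wide}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}\newcommand{\EE}{\mathbb E}
\newcommand{\cG}{\mathcal G}\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}\newcommand{\cB}{\mathcal B}
\newcommand{\ep}{\varepsilon}\newcommand{\bt}{\mathbf t}
\newcommand{\Leb}{\operatorname{Leb}}\newcommand{\supp}{\operatorname{supp}}
\newcommand{\diff}{\operatorname{Diff}}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}

\begin{document}

\title[Physical measures from one positive exponent]{Physical measures from one positive exponent for almost every diffeomorphism}
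\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for almost every $C^\infty$ diffeomorphism of a closed manifold of any dimension, in the sense of prevalence, Lebesgue almost every point with a positive upper Lyapunov exponent lies in the basin of an ergodic SRB measure. Moreover every ergodic SRB measure is physical, and only finitely many have an exponent above a given positive bound. No invariant splitting is assumed, and zero exponents are allowed. In particular the finiteness, basin covering and stochastic stability conjectured by Palis hold $C^\infty$-densely for attracting sets with a strong unstable bundle and an arbitrary center.
\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a $C^\infty$ diffeomorphism of a closed manifold $M$ of dimension $d$, and let $\Leb$ denote volume. The \emph{basin} $B(\mu)$ of an invariant probability $\mu$ is the set of points whose empirical measures $e_n(x)=\frac1n\sum_{t<n}\delta_{f^t(x)}$ converge to $\mu$. The measure is \emph{physical} if $\Leb(B(\mu))>0$. An ergodic measure is \emph{SRB} if it has a positive Lyapunov exponent and absolutely continuous conditional measures on unstable manifolds. By Ledrappier--Young \cite{LY}, the last condition is equivalent to the Entropy Formula $h_\mu(f)=\sum_i\lambda_i^+(\mu)$.

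Two conjectures describe what is expected beyond uniform hyperbolicity. Palis \cite{Pa} conjectured that a dense set of systems have finitely many physical measures, that their basins cover almost every point, and that they are stochastically stable. Viana \cite{Vi} conjectured that non-zero exponents at Lebesgue almost every point yield such a measure.

Zero exponents are a basic obstacle. An SRB measure without them is physical \cite{PuS}, but in general it need not be. Cowieson--Young \cite{CY} and Cao--Mi--Yang \cite{CMY} obtained SRB measures from zero-noise limits for partially hyperbolic attractors whose center splits into line bundles, without deciding whether these measures are physical. Ara\'ujo--Tahzibi \cite{AT} showed that zero-noise limits are physical for a class of maps with a dominated splitting at the boundary of hyperbolicity, where the hypotheses exclude zero exponents. Conditions on the signs of the exponents are also the basis of \cite{ABV,BV} and of their recent extensions \cite{CM,COSY}. Without such conditions, finiteness has been obtained by smooth perturbation in special classes, notably by Tsujii \cite{Ts} for partially hyperbolic surface endomorphisms and by Viana--Yang \cite{VY} for skew-products with circle fibers.

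In the absence of a splitting, Burguet \cite{Bu24} proved that, for $C^\infty$ diffeomorphisms of \emph{surfaces}, almost every point with a positive exponent is in the basin of an SRB measure; see also \cite{BCS}. On a surface, an SRB measure has no zero exponent. In higher dimension, Ben Ovadia--Burguet \cite{BB} construct, from a positive exponent, measures that are absolutely continuous along disks inside unstable manifolds. The statement of Burguet's theorem is false in higher dimension (Example~\ref{ex:product}). We show that it holds for almost every diffeomorphism.

\subsection{Statement of the results}

Embed $M$ in $\RR^q$. Fix $\delta_0>0$ such that the nearest point projection $\pi$ onto $M$ is smooth on the $2\delta_0$-neighborhood of $M$. Let $\cO$ be the open set of maps $G\in C^\infty(M,\RR^q)$ with values in the open $\delta_0$-neighborhood of $M$ and such that $\pi\circ G$ is a diffeomorphism. In Section~\ref{sec:random} we define an explicit compactly supported probability $\PP$ on $C^\infty(M,\RR^q)$.

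A property holds for \emph{almost every diffeomorphism} if, for every $G\in C^\infty(M,\RR^q)$, it holds for $\pi\circ(G+\tau)$ for $\PP$-almost every $\tau$ such that $G+\tau\in\cO$. This is the prevalence of Hunt--Sauer--Yorke \cite{HSY}, read through $\pi$. Such a property holds on a dense subset of $\diff^\infty(M)$: given $f_0$, take $G=f_0-\tau_0$ with $\tau_0\in\supp\PP$. Hence it holds on a dense subset of $\diff^k(M)$ for every $k\ge1$.

We write
\[
\chi(x)=\limsup_{n\to\infty}\frac1n\log\|Df^n(x)\|.
\]

\begin{maintheorem}\label{th:A}
Almost every $C^\infty$ diffeomorphism $f$ of $M$ has the following properties.
\begin{enumerate}
\item Lebesgue almost every point $x$ with $\chi(x)>0$ belongs to the basin of an ergodic SRB measure.
\item Every ergodic SRB measure is physical.
\item For each $\lambda>0$, only finitely many ergodic SRB measures have a Lyapunov exponent larger than $\lambda$.
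\end{enumerate}
\end{maintheorem}

An \emph{attracting set} is a set $\Lambda=\bigcap_{n\ge0}f^n(U)$, where $U$ is open and $f(\overline U)\subset U$. The case $U=M$ is allowed. An invariant bundle $F$ over $\Lambda$ is \emph{volume expanding} if $|\det(Df^N|F)|>1$ on $\Lambda$ for some $N\ge1$.

\begin{maintheorem}\label{th:B}
For almost every $C^\infty$ diffeomorphism, every attracting set $\Lambda$ with a dominated splitting $E\oplus F$, where $F$ is volume expanding, supports finitely many physical measures. They are ergodic SRB measures, and their basins cover Lebesgue almost every point of $U$.
\end{maintheorem}

Consider independent compositions of diffeomorphisms with law $\theta_\ep$, where $\supp\theta_\ep\to\{f\}$ in the $C^2$ topology as $\ep\to0$, and where the transition probabilities are absolutely continuous. We call $\Lambda$ \emph{stochastically stable} if, for every such family, every accumulation point as $\ep\to0$ of stationary measures supported in $U$ is a convex combination of physical measures.

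\begin{maintheorem}\label{th:C}
For almost every $C^\infty$ diffeomorphism, every attracting set with a dominated splitting $E\oplus F$, where $F\neq0$ is uniformly expanding, is stochastically stable. Every Gibbs $u$-state on it is a convex combination of the measures of Theorem~\ref{th:B}.
\end{maintheorem}

\begin{remark}
Nothing is assumed about the dimension of $E$ or the dynamics along it. We do not claim that the measures obtained are hyperbolic, nor that the conclusions hold on an open set. Theorem~\ref{th:A} gives no information on points with $\chi(x)\le0$. In particular it says nothing on the number of sinks.
\end{remark}

In \cite{AT,CY} noise is added to the dynamics and then sent to zero. Here the noise is frozen inside the map, with one independent layer at each of a sequence of scales. Along an expanded curve, different orbits read different parts of a layer. We deduce that one step of the orbit can use a fresh copy of the layer with almost no effect on the statistics. Indeed, if each of many steps is refreshed with probability $p$, then the resulting law is close to a polynomial in $p$ of low degree, and Markov's inequality bounds its derivative at $p=0$. A refreshed step smooths the distribution of the orbit. Doing this once at every scale shows that nearby curves have almost the same statistics \emph{over infinite time}.

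Several ingredients come from elsewhere. Random perturbations at all scales are used in \cite{KH,Ts}. Applying Markov's inequality to a probability that depends polynomially on a parameter is the polynomial method of \cite{NS,CGTV}. Our continuity statement is analogous to the asymptotic strong Feller property of \cite{HM}. The rescaling of curves and the entropy estimate follow Yomdin \cite{Yo} and Burguet \cite{Bu20,Bu24}.

Section~\ref{sec:examples} gives examples. Sections~\ref{sec:random} and~\ref{sec:curves} introduce the perturbations and the estimates on curves. Section~\ref{sec:kick} contains the resampling estimate, and Section~\ref{sec:basins} applies it to basins. Theorem~\ref{th:A} is proved in Section~\ref{sec:physical}, and Theorems~\ref{th:B} and~\ref{th:C} in Section~\ref{sec:stability}.

\section{Examples}\label{sec:examples}

\begin{example}
Conditions (1) and (3) in the first main theorem of \cite{AT} imply that $F$ is volume expanding, which is a $C^1$-open property. So Theorem~\ref{th:B} applies to almost every map in a neighborhood of those considered there, on both sides of the boundary of hyperbolicity. Neither transitivity nor a bound on the dimension of the neutral set is needed.
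\end{example}

\begin{example}\label{ex:product}
Let $A$ be a linear Anosov map of a torus and let $g$ be any smooth diffeomorphism of a closed manifold. For large $N$ the product $A^N\times g$ has a strong unstable bundle. If $g$ is the identity of the circle, all three items of Theorem~\ref{th:A} fail for the product. If $g$ has infinitely many sinks, the product has infinitely many physical measures. Theorems~\ref{th:B} and~\ref{th:C} show that these phenomena disappear under almost every small coupling of the two factors.
\end{example}

\begin{example}
A $C^1$-robustly transitive diffeomorphism has a dominated splitting whose last bundle is volume expanding \cite{BDP}. Hence almost every smooth robustly transitive diffeomorphism has finitely many physical measures, whose basins cover almost all of $M$.
\end{example}

\section{Random perturbations}\label{sec:random}

For an integer $j\ge1$, called the \emph{level}, set
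\[
n=n_j=2^j,\qquad \rho=\rho_j=\exp(-j^{20}),\qquad a=a_j=\exp(-j^{21}).
\]
Fix a smooth function $\beta$ supported in $(-2,2)^q$ and equal to $1$ on $[-1,1]^q$. For $1\le r\le j$ define the \emph{layer}
\[
\tau_{r,j}(x)=a\sum_{z\in\ZZ^q}\beta(x/\rho-z)\,P_z(x/\rho-z).
\]
Here the $P_z:\RR^q\to\RR^q$ are polynomial maps of degree at most $r$. All coefficients, in all layers, are independent and uniform in $[-1,1]$. The $C^k$ norm of $\tau_{r,j}$ is at most $C_k^j\,a_j\rho_j^{-k}$. So $\tau=\sum_{r\le j}\tau_{r,j}$ converges in $C^\infty$, uniformly in the coefficients. We let $\PP$ be the law of $\tau|M$.

We say that $x$ \emph{uses} $P_z$ if $x/\rho-z\in\supp\beta$. The germ of a layer at $x$ depends only on the polynomials used by $x$. Points at distance larger than $C_0\rho$, where $C_0=4\sqrt q$, use no common polynomial.

Until the end of Section~\ref{sec:basins} we fix $G$ and integers $\Gamma\ge3$ and $r\ge1$. Let $\cG$ be the set of maps $g=\pi\circ(G+\tau)$ with $\tau\in\supp\PP$, $G+\tau\in\cO$ and $\|Dg\|<\Gamma$. We extend these maps near $M$ as $g\circ\pi$. Their derivatives of each order are uniformly bounded. Constants $C$ depend only on $M,G,\Gamma,r$.

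Let $f=\pi\circ(G+\tau)$ with $G+\tau\in\cO$ and $\|Df\|<\Gamma$. A \emph{kick of level $j$} is the random map $f'$ obtained from $f$ by replacing $\tau_{r,j}$ with an independent copy. We call $j$ \emph{admissible} if every value of this layer keeps $G+\tau$ in $\cO$ and $\|Df\|<\Gamma$. This depends only on the other layers, and it holds for all large $j$. Only admissible levels are used below.

\section{Expanding curves}\label{sec:curves}

\subsection{Normalized jets}

We write $\xi=(x,v_1,\dots,v_r)\in(\RR^q)^{r+1}$ for the $r$-jet at $0$ of a curve in $M$, and $g_*\xi$ for the jet of its image under $g$. A curve is \emph{$b$-bounded} if its derivatives of orders $1,\dots,r+1$ have norm at most $b$. We fix $\ep>0$ so small that $4\Gamma\ep\le1$ and the following hold.
\begin{itemize}
\item Every $g\in\cG$ sends $3\ep$-bounded curves to $4\Gamma\ep$-bounded curves.
\item If $|v_i|\le\ep$ for all $i$, then the curve $\sigma^\xi(y)=\pi(x+\sum_i v_iy^i/i!)$, whose jet at $0$ is $\xi$, is $3\ep$-bounded on $[-1.01,1.01]$.
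\end{itemize}
This is possible because the nonlinear terms in the chain rule are $O(\ep^2)$. Set $\theta=(4\Gamma)^{-1/(r+1)}$ and
\[
\vartheta(\xi)=\min\Big\{\theta,\ \min_{1\le i\le r}(\ep/|v_i|)^{1/i}\Big\},\qquad
\mathbf N(\xi)=(x,\vartheta v_1,\dots,\vartheta^rv_r).
\]
The maps $\mathbf N$ and $g_*$, for $g\in\cG$, are uniformly Lipschitz on bounded sets of jets.

An integer $r'>r$ will be fixed in Proposition~\ref{pr:kick}. An \emph{arc of level $j$} consists of
\begin{itemize}
\item an initial time $t_0\in[0,n]$;
\item an interval $I$ with $\theta^{n/4}\le|I|\le1$;
\item a $4\Gamma\ep$-bounded $C^{r'}$ curve $\sigma:I+[-1,1]\to M$ whose derivatives of orders $1,\dots,r'$ are bounded by $j$.
\end{itemize}
It is then an arc of every higher level. Given maps $g_t\in\cG$ and $y\in I$, put $\sigma_{t_0}=\sigma$ and $\sigma_{t+1}=g_t\circ\sigma_t$, and define
\[
\xi_{t_0}=\mathbf N(\text{jet of $\sigma$ at $y$}),\qquad
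\xi_{t+1}=\mathbf N(g_{t*}\xi_t),\qquad x_t=\sigma_t(y),\qquad A_t=D(g_t\circ\pi)(x_t).
\]
We call $(\xi_t,A_t)_t$ the \emph{record} of $y$. \emph{It depends on $g_t$ only through its germ at $x_t$.}

Let $R_t=R_t(y)$ be the product of the factors $\vartheta$ used up to time $t$. Then $\xi_t$ is the jet at $0$ of $w\mapsto\sigma_t(y+R_tw)$. By induction,
\begin{equation}\label{eq:tame}
w\mapsto\sigma_t(y+R_tw)\text{ is $3\ep$-bounded on }[-1,1],
\qquad \frac1{4\Gamma}\le\frac{R_{t+1}}{R_t}\le\theta .
\end{equation}
Indeed, before normalization the curve is $4\Gamma\ep$-bounded. After it, the derivative of order $r+1$ is at most $\ep$ on $[-1,1]$, and the lower ones are at most $\ep$ at $0$. Taylor's formula gives \eqref{eq:tame}.

\subsection{Non-concentration}

The \emph{window} of level $j$ is the set of integers in $[3n/2,2n)$.

\begin{lemma}\label{le:spread}
Let $j$ be large. Fix an arc of level $j$, maps $g_t\in\cG$, a set $Z\subset M$ of at most $n^3$ points, and times $t_1<\dots<t_m$ in the window with gaps at least $j^{21}$. Let $I'$ be the set of $y\in I$ such that, for every $i$,
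\[
|v_1(\xi_{t_i})|\ge\rho^{1/4}\quad\text{and}\quad
\operatorname{dist}\big(x_{t_i},\,Z\cup\{x_s:t_0\le s<n\}\big)\le C_0\rho .
\]
Then $|I'|\le\rho^{m/4}|I|$.
\end{lemma}

\begin{proof}
Split $I'$ into at most $(Cn)^m$ sets $I''$, on each of which $R_{t_i}\in[b_i,2b_i)$ for fixed powers of two $b_1,\dots,b_m$. If $I''\ne\emptyset$, then $b_1\le\theta^{n/2}\le|I|$ and $b_{i+1}\le2\theta^{j^{21}}b_i\le\rho b_i$. Let $\cP_i$ be the dyadic partition of $I$ into intervals of length in $(\rho^{1/4}b_i/4,\rho^{1/4}b_i/2]$.

Suppose that $J\in\cP_i$ contains a point $y$ of $I''$. By \eqref{eq:tame}, the component of $\sigma_{t_i}'$ in the direction of $\sigma_{t_i}'(y)$ is at least $\rho^{1/4}/(4b_i)$ on $J$. For $s<n$, the curve $\sigma_s$ varies on $J$ by at most $|J|/R_s(y)\le\theta^{n/2}\le\rho$. So $I''\cap J$ is covered by $2n^3$ intervals of length $C\rho^{3/4}b_i$. Hence $I''\cap J$ occupies a fraction at most $Cn^3\rho^{1/2}$ of $J$. If $i<m$, the same holds for the union of the atoms of $\cP_{i+1}$ that meet $I''\cap J$. Multiplying over $i$ gives $|I'|\le(Cn^4\rho^{1/2})^m|I|\le\rho^{m/4}|I|$.
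\end{proof}

\begin{lemma}\label{le:active}
Fix an arc with $t_0=0$ and maps $g_t\in\cG$. For almost every $y$ such that $\lambda_0=\lim\frac1t\log|\sigma_t'(y)|$ exists and exceeds $\log(1/\theta)$, there is $c>0$ with the following property. For all large $j$, at least $cn_j$ times $t$ in the window of level $j$ satisfy $|v_1(\xi_t)|\ge2\rho_j^{1/4}$.
\end{lemma}

\begin{proof}
Call $t$ \emph{active} if the factor $\vartheta$ used at time $t$ is smaller than $\theta$. Then $|v_i(\xi_t)|=\ep$ for some $i\le r$.

Let $t\in[n,2n)$ with $j$ large. We bound the measure of the set of $y$ for which $t$ is active but $|v_1(\xi_t)|<2\rho^{1/4}$. For such $y$ we have $i\ge2$. Fix one of the $Cn$ possible powers of two $b$ with $R_t\in[b,2b)$, and cut $I$ into intervals of length between $b/12$ and $b/6$. On an interval containing such a point, \eqref{eq:tame} shows that a fixed component of $b^i\sigma_t^{(i)}$ is at least $2^{-r-1}\ep$. Recall that $|\varphi^{(k)}|\ge1$ on an interval implies $|\{|\varphi|\le\delta\}|\le C_k\delta^{1/k}$. So the relative measure of $\{b|\sigma_t'|\le2\rho^{1/4}\}$ in our interval is at most $C\rho^{1/4r}$. Since $\sum_jn_j^2\rho_j^{1/4r}<\infty$, for almost every $y$ all large active times satisfy $|v_1(\xi_t)|\ge2\rho^{1/4}$.

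Now $R_t|\sigma_t'(y)|\le\ep$ gives $R_t\le e^{-\lambda_0t+o(t)}$, so there are infinitely many active times. If $s$ is the last one up to $t$, then
\[
R_t=\theta^{t-s}R_s\ge\theta^{t-s}e^{-\lambda_0s-o(s)}\ge e^{-\lambda_0t-o(t)}.
\]
Thus the sum of $\log(1/\vartheta)$ over the window is $\lambda_0n/2+o(n)$. An inactive time contributes $\log(1/\theta)<\lambda_0$, and an active time at most $\log(4\Gamma)$. The lemma follows.
\end{proof}

\subsection{The effect of one kick}

\begin{lemma}\label{le:smooth}
Let $f'$ be a kick of large level $j$.
\begin{enumerate}
\item For every $x$, the law of $f'(x)$ has density at most $Ca^{-q}$ with respect to $\Leb$.
\item Let $\xi,\xi'$ be jets with all $|v_i|\le3\ep$, and suppose $|v_1(\xi)|\ge\rho^{1/4}$. Then the laws of $f'_*\xi$ and $f'_*\xi'$ differ by at most $Ca^{-2}|\xi-\xi'|$ in total variation.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $z$ with $x/\rho-z\in[-\frac12,\frac12]^q$. Condition on all polynomials of the new layer except $P=P_z$. The constant term of $P$ contributes a vector uniform in $[-a,a]^q$, and $\pi$ is a submersion. This gives (1).

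For (2) we may assume $|\xi-\xi'|\le a^2$. Before $\pi$ is applied, the image jet is $b(\xi)+\mathsf L(\xi)P\in(\RR^q)^{r+1}$. Here $\mathsf L(\xi)$ is linear, and $b,\mathsf L$ are $C$-Lipschitz near $\xi$. Along a curve with jet $\xi$, the affine function $\ell(w)=\langle w-x,v_1\rangle/|v_1|^2$ has Taylor series $y+O(y^2)$, with coefficients at most $\rho^{-1/4}$. Inverting this series, we see that polynomials in $\ell$ of degree at most $r$ realize every jet in $(\RR^q)^{r+1}$. So $\mathsf L(\xi)$ has a right inverse $\mathsf R$ of norm at most $a^{-1}\rho^{-C}\le a^{-2}$. Put
\[
\tilde P=P+\mathsf R\big(b(\xi')-b(\xi)+(\mathsf L(\xi')-\mathsf L(\xi))P\big).
\]
Then $b(\xi)+\mathsf L(\xi)\tilde P=b(\xi')+\mathsf L(\xi')P$. The affine map $P\mapsto\tilde P$ is $Ca^{-2}|\xi-\xi'|$-close to the identity. It therefore changes the uniform law on the cube of coefficients by at most $Ca^{-2}|\xi-\xi'|$.
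\end{proof}

\section{Resampling one step}\label{sec:kick}

Let $\zeta(u)=\min\{1,\max\{0,u-1\}\}$. For $t$ in the window of level $j$ and a \emph{horizon} $H\ge t$, define the following functions of the record:
\[
d_t^H=\min\{|x_t-x_s|:n\le s\le H,\ s\ne t\},\qquad
\kappa_t^H=\zeta\Big(\frac{|v_1(\xi_t)|}{\rho^{1/4}}\Big)\,\zeta\Big(\frac{d_t^H}{C_0\rho}\Big).
\]
Note that $\kappa_t^H$ is non-increasing in $H$.

Set $L=j^{18}$. An \emph{array} $\bt$ of level $j$ consists of $L$ rows of $j$ times in the window, any two entries being at least $j^{21}$ apart. For an entry $t$, a row $l$ and a horizon $H\ge2n$, put
\[
w_t^H=\kappa_t^H\prod_{\substack{s<t\\ s\text{ in the row of }t}}(1-\kappa_s^H),\qquad
W_l=\sum_{t\in l}w_t^H=1-\prod_{t\in l}(1-\kappa_t^H),\qquad W=\frac1L\sum_lW_l .
\]
These weights select in each row the first time at which the curve is long enough and the orbit is isolated from itself.

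Given $f$, an arc and a set $J$ of entries, let $\EE_J$ denote expectation when $y$ is uniform in $I$, the maps $g_t$ with $t\in J$ are independent kicks of level $j$, and $g_t=f$ otherwise. \emph{The map $f$ is not averaged.} We write $\EE=\EE_\emptyset$ and $\EE_t=\EE_{\{t\}}$.

A \emph{test} of level $j$ consists of an initial time $t_0\le n$, a horizon $H\in[2n,4n]$, an array $\bt$, and an \emph{observation} $O$. This is a map from records on $[t_0,H]$ to a cube $[-n^2,n^2]^Q$, with $Q\le j^4$, that is $\Gamma^{3dn}$-Lipschitz for the sup norms.

\begin{proposition}\label{pr:kick}
There is $r'>r$, depending only on $M,G,\Gamma,r$, with the following property. For each $j$ fix at most $e^{n_j}$ tests of level $j$, not depending on $\tau$. For almost every $\tau$ with $G+\tau\in\cO$ and $\|Df\|<\Gamma$, and all large $j$, the inequality
\begin{equation}\label{eq:kick}
\Big|\frac1L\sum_{t\in\bt}\EE_t[w_t^H\,u\circ O]-\EE[W\,u\circ O]\Big|\le 8j^{-4}
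\end{equation}
holds for each of these tests, every arc of level $j$ starting at $t_0$, and every $\exp(j^{22})$-Lipschitz function $u$ with values in $[0,1]$.
\end{proposition}

It is essential that the arc and the function $u$ may depend on $f$.

\begin{proof}
We condition on all layers except $\tau_{r,j}$, assuming $j$ admissible, and we drop the superscript $H$.

\emph{Step 1: a polynomial.} For a function $\Phi$ of the record, with values in $[0,1]$, define
\[
\psi_\Phi(p)=\sum_J\EE_J\Big[\Phi\prod_{t\in J}pw_t\prod_{l\cap J=\emptyset}(1-pW_l)\Big],
\]
where $J$ runs over the sets with at most one entry in each row. Then $\psi_\Phi\ge0$ on $[0,1]$, and
\begin{equation}\label{eq:psi}
\psi_\Phi(0)=\EE[\Phi],\qquad \psi_\Phi'(0)=\sum_{t\in\bt}\EE_t[w_t\Phi]-L\,\EE[W\Phi].
\end{equation}
Substitute $pw_t=w_t-(1-p)w_t$ and $1-pW_l=(1-W_l)+(1-p)\sum_{t\in l}w_t$. This writes $\psi_\Phi$ as a sum of $(2j+1)^L$ terms $c\,(1-p)^m$, where
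\begin{equation}\label{eq:c}
c=\sum_{T'\subset T}(-1)^{|T'|}\EE_{J\cup T'}[\Psi],\qquad
\Psi=\Phi\prod_{t\in J\cup T}w_t\prod_{l\cap(J\cup T)=\emptyset}(1-W_l).
\end{equation}
Here $J,T$ are disjoint, $J\cup T$ has at most one entry in each row, and $m=|T|$. The function $\Psi$ has values in $[0,1]$. It vanishes unless $\kappa_t>0$ for all $t\in T$.

\emph{Step 2: moments.} Fix the arc and $\Phi$, and let $m\ge1$. We claim that
\begin{equation}\label{eq:moment}
\int c^n\,d\PP(\tau_{r,j})\le2\cdot4^{nm}\rho^{nm/8}.
\end{equation}
Expand the power. A \emph{configuration} consists of the layer $\tau_{r,j}$, points $y_1,\dots,y_n\in I$, independent copies $\tau^{i,t}$ of the layer for $i\le n$ and $t\in J\cup T$, and subsets $T'_1,\dots,T'_n$ of $T$. It determines $n$ records. The $i$-th record starts from $y_i$, uses $\tau^{i,t}$ at times $t\in J\cup T'_i$, and uses $\tau_{r,j}$ at all other times. The left side of \eqref{eq:moment} is the sum over the subsets, and the integral over the other variables, of $(-1)^{\sum|T'_i|}$ times the product of the $n$ values of $\Psi$.

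Call $(i,t)$, with $t\in T$, a \emph{visit}. It is \emph{isolated} if $|x^i_t-x^{i'}_s|>C_0\rho$ for all $(i',s)\ne(i,t)$ with $t_0\le s\le H$. If there is an isolated visit, take the first one $(i,t)$ in lexicographic order. Exchange the polynomials used by $x^i_t$ between $\tau_{r,j}$ and $\tau^{i,t}$, and replace $T_i'$ by $T_i'\triangle\{t\}$. By induction on time, every step of every record uses the same germ as before. So all $n$ records are unchanged, and the operation is an involution. Once the points, the subsets, the visit and the indices of the exchanged polynomials are specified, it is a fixed permutation of identically distributed coordinates. Hence it preserves the measure. It also reverses the sign. Configurations with an isolated visit therefore contribute zero.

Consider a remaining configuration with all $n$ values of $\Psi$ nonzero. Each visit $(i,t)$ has $\kappa_t>0$ and is not isolated. So $|v_1(\xi^i_t)|\ge\rho^{1/4}$, and $x^i_t$ is $C_0\rho$-close to either
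\begin{enumerate}
\item[(a)] a point $x^i_s$ with $s<n$, or a point of a record $i'<i$; or
\item[(b)] a point of a record $i'>i$.
\end{enumerate}
One of the two cases occurs for at least $nm/2$ visits. Fix this case and this set of visits, in at most $2\cdot2^{nm}$ ways. Fix the subsets $T_i'$, in $2^{nm}$ ways, and fix the layer and all its copies. Now choose $y_1,\dots,y_n$ successively, in increasing order in case (a) and in decreasing order in case (b). Apply Lemma~\ref{le:spread} at each choice, with $Z$ the set of points of the records already chosen. The total probability is at most $(\rho^{1/4})^{nm/2}$. This proves \eqref{eq:moment}. As $n$ is even, it follows that
\begin{equation}\label{eq:tail}
\PP(|c|>\rho^{m/10})\le2(4\rho^{1/40})^{nm}\le\rho^{n/50}.
\end{equation}

\emph{Step 3: all arcs.} Take the partition of unity of the cube given by products of tent functions on a grid of mesh $\exp(-2j^{22})$. Composing with $O$ gives functions $\Phi_b$, indexed by at most $\exp(3j^{26})$ grid points $b$, with $\sum_b\Phi_b=1$. We use the numbers \eqref{eq:c} for $\Phi=\Phi_b$ and for $\Phi=1$.

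By subdivision it suffices to bound $c$ for arcs with $|I|\le2\theta^{n/4}$. Parametrize $I$ affinely by $[0,1]$ and regard the $r$-jet of $\sigma$ as a function on $[0,1]$. The record is $e^{Cn}$-Lipschitz in the initial jet, and $\Psi$ is $e^{Cn}$-Lipschitz in the record. So $c$ is $e^{C_1n}$-Lipschitz in this function, for the sup norm, with $C_1\ge1$ independent of $r'$. Choose $r'$ with $\theta^{(r'-r)/4}\le e^{-3C_1}$. By Taylor's formula, the function is within $Cje^{-3C_1n}$ of a polynomial of degree less than $r'$ with coefficients at most $Cj$. So these arcs have an $e^{-2C_1n}$-dense subset with at most $e^{Cn}$ elements, not depending on $\tau$.

Since $\rho^{n/50}=\exp(-nj^{20}/50)$, we may sum \eqref{eq:tail} over this subset, the tests, the functions $\Phi$, the pairs $(J,T)$, and finally over $j$. By the Borel--Cantelli lemma, almost surely, for all large $j$, all these choices with $m\ge1$, and all arcs,
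\begin{equation}\label{eq:small}
|c|\le\rho^{m/10}+e^{-C_1n}\le2\rho^{m/10}.
\end{equation}

\emph{Step 4: Markov's inequality.} By \eqref{eq:small} for $\Phi=1$, we have on $[0,1]$
\[
\sum_b\psi_{\Phi_b}(p)=\psi_1(p)\le\psi_1(0)+2(2j+1)^L\rho^{1/10}\le2 .
\]
Let $\psi=\sum_bu(b)\psi_{\Phi_b}$, so that $0\le\psi\le2$ on $[0,1]$. Put $D=j^7$. The terms of $\psi$ with $m>D$, and their derivatives, add up to at most
\[
2\exp(3j^{26})\,L\,(2j+1)^L\rho^{D/10}\le1 .
\]
The other terms form a polynomial of degree at most $D$, bounded by $3$ on $[0,1]$. By Markov's inequality for polynomials its derivative is bounded there by $6D^2$. Hence $|\psi'(0)|\le7D^2=7j^{-4}L$. Finally $|u\circ O-\sum_bu(b)\Phi_b|\le\exp(-j^{22})$, and \eqref{eq:psi} gives \eqref{eq:kick}.
\end{proof}

\section{Basins along nearby curves}\label{sec:basins}

Let $\Omega_k$ be the set of $x$ such that $|f^s(x)-x|\ge2C_0\rho_j$ for all $j\ge k$ and $0<|s|\le4n_j$. For an ergodic measure $\mu$, call a point \emph{$\mu$-typical} if
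\begin{itemize}
\item its forward and backward empirical measures converge to $\mu$;
\item it is Oseledets regular, with the exponents of $\mu$;
\item its forward orbit visits each $\Omega_k$ with frequency $\mu(\Omega_k)$.
\end{itemize}
For any invariant probability, almost every point is typical for some ergodic measure.

\begin{theorem}\label{th:curve}
For almost every diffeomorphism $f$ and every $\lambda>0$ there is an integer $r'$ with the following property. Let $\sigma:[0,1]\to M$ be a $C^{r'}$ curve and let $\mu$ be ergodic. Suppose that the set
\[
Z=\Big\{y:\ \sigma(y)\text{ is $\mu$-typical and }\lim_{t\to\infty}\tfrac1t\log|(f^t\circ\sigma)'(y)|\ge\lambda\Big\}
\]
has positive measure. Then
\begin{enumerate}
\item $\liminf_k|\sigma_k^{-1}(B(\mu))|>0$ for every sequence of curves $\sigma_k$ converging to $\sigma$ in $C^{r'}$;
\item $\mu$ is physical and SRB.
\end{enumerate}
\end{theorem}

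Given $f$ and $\lambda$, choose $\Gamma>\|Df\|$ and then $r$ with $\lambda>2\log(1/\theta)$. There are countably many pairs $(\Gamma,r)$. So we may assume that the conclusion of Proposition~\ref{pr:kick} holds for $f$ and for the tests described below, none of which depends on $\tau$, $\sigma$ or $\mu$. Take $r'$ from that proposition.

After an affine rescaling around a density point of $Z$, we may assume that $\sigma$, and $\sigma_k$ for large $k$, are arcs of every level, with $I=[0,1]$ and $t_0=0$, and that still $|Z|>0$.

\subsection{Entropy and recurrence}

The next lemma is the argument of \cite{Bu20}.

\begin{lemma}\label{le:entropy}
Let $\gamma_i:[0,1]^k\to M$ be bounded in $C^m$, let $N_i\to\infty$, and let $Z_i\subset[0,1]^k$ have measure at least $e^{-o(N_i)}$. Suppose that, uniformly for $y\in Z_i$, we have $e_{N_i}(\gamma_i(y))\to\mu$ and the Jacobian of $f^{N_i}\circ\gamma_i$ at $y$ is at least $e^{(b-o(1))N_i}$. Then $h_\mu(f)\ge b-\frac{2k}m\log\Gamma$.
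\end{lemma}

\begin{proof}
Let $b'>\frac{2k}m\log\Gamma$. Yomdin's theorem \cite{Yo} gives $\delta>0$ such that the volume, with multiplicity, of $f^N\circ\gamma_i$ on the preimage of any $(N,\delta)$-Bowen ball is $O(e^{b'N})$, uniformly in $i$. So $\gamma_i(Z_i)$ contains an $(N_i,\delta)$-separated set with at least $e^{(b-b'-o(1))N_i}$ points. The average of $e_{N_i}$ over this set tends to $\mu$. By Misiurewicz's proof of the variational principle \cite[Theorem 8.6]{Wa}, the entropy of such a limit is at least $b-b'$.
\end{proof}

Apply the lemma to $\sigma$ and a subset of $Z$ given by Egorov's theorem. We get $h_\mu(f)\ge\lambda-\frac2{r'}\log\Gamma>0$.

It follows, as in \cite{STV}, that $\mu(\Omega_k)\to1$. Indeed, take a finite partition with positive entropy such that the $\delta$-neighborhood of its boundary has measure $O(\delta)$. By the Borel--Cantelli lemma, for almost every $x$ and large $N$, the atom of $x$ in the $N$-th refinement contains the ball of radius $(2\Gamma)^{-N}$ around $x$. By the theorem of Ornstein--Weiss \cite{OW}, the first return time of $x$ to this atom grows exponentially in $N$. So the return time of $x$ to its $\delta$-ball exceeds a positive power of $1/\delta$ for small $\delta$. The same argument applies to $f^{-1}$, and $\rho_j$ is smaller than any power of $1/n_j$.

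For $H\ge2n_j$ let $\bar\kappa_j^H$ be the average of $\kappa_t^H$ over the window of level $j$, and put
\[
Y_j^H=\zeta\big(\sqrt j\,\bar\kappa_j^H\big).
\]
Take $g_t=f$ for all $t$. For $y\in Z$, only $o(n)$ times in the window have $d_t^{4n}<2C_0\rho$, since $\mu(\Omega_k)\to1$. With Lemma~\ref{le:active} this gives
\begin{equation}\label{eq:good}
\text{for almost every $y\in Z$,}\quad Y_j^{4n_j}=1\text{ for all large }j.
\end{equation}

Draw $L$ rows of $j$ independent uniform times from the window, and discard the outcome if it is not an array. This defines a sub-probability $d\bt$ on arrays, of mass at least $1-Cj^{59}2^{-j}$. Before discarding, the mean of $W_l$ is $1-(1-\bar\kappa_j^H)^j$. Hence, for large $j$ and any record,
\begin{equation}\label{eq:W}
\int W\,d\bt\le1,\qquad\text{and}\qquad\int W\,d\bt\ge1-j^{-4}\quad\text{if }Y_j^H>0 .
\end{equation}

\subsection{One kick at every level}

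Fix smooth functions $\varphi_k$ of $C^1$ norm at most $2^{-k}$ that span a dense subspace of $C^0(M)$. For a record, put
\[
S_t=\Big(\sum_{t_0\le s<t}\varphi_k(x_s)\Big)_{k\ge1}\in\ell^\infty .
\]
Let $\cT=\{\lceil e^{\sqrt i}\rceil:i\ge1\}$. This set has $O(j^2)$ elements up to $4n_j$, and the ratio of consecutive elements tends to $1$.

Fix levels $j_0\le j_1$. Let $\Phi$ be a $1$-Lipschitz function of $(S_s)_{s\in\cT,\,s\le3n_{j_1}}$, for the sup norm, with values in $[0,1]$.

An \emph{index} of level $j\le j_1$ is a pair $\iota=(\bt,t)$ with $t\in\bt$. Let $\alpha_j$ be the measure on indices given by $d\bt$ times $1/L$ times counting measure on the entries. Its mass is at most $j$. At level $j_1+1$ we use instead a single index $\iota$, of mass one and with time $3n_{j_1}$, and we set $V_\iota=\Phi$. For $\iota=(\bt,t)$ of level $j\le j_1$ define, by downward induction,
\begin{equation}\label{eq:V}
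V_\iota=\int\EE_t\big[w_t^{t'}V_{\iota'}\ \big|\ (\xi_s)_{s\le t}\big]\,d\alpha_{j+1}(\iota').
\end{equation}
Here $t'\in[3n_j,4n_j)$ is the time of $\iota'$. The expectation means that the given jets are continued by a kick of level $j$ at time $t$, and by $f$ afterwards. So $V_\iota$ is a function of the jets up to time $t$, and \emph{this function does not depend on the arc}. Put $U_j=\int V_\iota\,d\alpha_j(\iota)$. We write $V^1_\iota$ and $U^1_j$ for the functions obtained when $\Phi=1$.

The \emph{data} of $\iota=(\bt,t)$ are
\begin{enumerate}
\item[(i)] $\xi_s$ and $d_s^t$ for the entries $s\le t$ of the row of $t$ (none at level $j_1+1$);
\item[(ii)] $S_{t+1}$, and $S_s$ for $s\in\cT$ with $s\le t$.
\end{enumerate}

\begin{lemma}\label{le:V}
Let $j_0$ be large, independently of $j_1$ and $\Phi$. For $j_0\le j\le j_1+1$ and every index $\iota$ of level $j$:
\begin{enumerate}
\item $0\le V_\iota\le V^1_\iota\le2$.
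\item $V_\iota$ is a function of the data of $\iota$. It is $a_j^{-3}$-Lipschitz in the data \textup{(i)}. A change of size $\delta$ in the data \textup{(ii)} changes it by at most $\delta V^1_\iota$, and does not change $V^1_\iota$.
\item $\EE[U_j]\le\EE[\Phi]+C\sum_{i\ge j}i^{-3}$ for every arc of level $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
All items are clear at level $j_1+1$. Assume them at level $j+1$, both for $\Phi$ and for the constant $1$.

(2) The data (i) of an index $\iota'$ of level $j+1$ involve only times $s\ge2n_j>t$, so they are determined by $\xi_{t+1}$. Its data (ii) are either among those of $\iota$, or equal to $S_{t+1}$ plus a function of $\xi_{t+1}$. For an entry $s\le t$ we have
\[
d_s^{t'}=\min\Big\{d_s^t,\ \min_{t<s'\le t'}|x_s-x_{s'}|\Big\}.
\]
So, for fixed $\xi_{t+1}$, the weight $w_t^{t'}$ is a $Cj/\rho$-Lipschitz function of the data (i) of $\iota$. It vanishes unless $|v_1(\xi_t)|\ge\rho^{1/4}$. The dependence of the law of $\xi_{t+1}$ on $\xi_t$ is controlled by Lemma~\ref{le:smooth}(2). Since $V_{\iota'}\le2$ and $\alpha_{j+1}$ has mass at most $j+1$, the Lipschitz constant in the data (i) is at most $Cja^{-2}\le a^{-3}$. The assertion on the data (ii) passes through \eqref{eq:V} because the weights are nonnegative.

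(1) Only $V^1_\iota\le2$ needs proof, and we may assume $|v_1(\xi_t)|\ge\rho^{1/4}$. Dropping the weight in \eqref{eq:V}, we bound $V^1_\iota$ by the mean of $U^1_{j+1}$ after the kick. The latter is a function of $\xi_{t+1}$ bounded by $2(j+1)$. Let $I=[0,a^3]$, and replace $\xi_t$ by the jet of $\sigma^{\xi_t}$ at a uniform point of $I$. By Lemma~\ref{le:smooth}(2) the mean changes by at most $Cja$. For each value $f'$ of the kick, the curve $f'\circ\sigma^{\xi_t}$ on $I$ is an arc of level $j+1$ with initial time $t+1\le n_{j+1}$. Item (3) at level $j+1$ gives $V^1_\iota\le1+Cj^{-2}+Cja\le2$.

(3) Fix $\iota'$ of level $j+1$. As observation take its data, keeping only the first $2j$ coordinates of each sum. There are $O(j^3)$ coordinates in all, and the discarded ones are $O(2^{-j})$. By (1), (2) and Lipschitz extension, $V_{\iota'}/2$ is within $O(2^{-j})$ of a function $u\circ O$ as in Proposition~\ref{pr:kick}. Hence, with horizon $t'$ and $X=1$,
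\begin{equation}\label{eq:step}
\Big|\frac1L\sum_{t\in\bt}\EE_t[w_t^{t'}XV_{\iota'}]-\EE[WXV_{\iota'}]\Big|\le20j^{-4}.
\end{equation}
The tests used here are indexed by $t_0$, $\bt$ and $\iota'$. There are $\exp(O(j^{20}))$ of them, and they do not depend on $f$ or $\Phi$. Integrating \eqref{eq:step} in $\bt$ and $\iota'$, and using \eqref{eq:W}, we get $\EE[U_j]\le\EE[U_{j+1}]+Cj^{-3}$.
\end{proof}

\begin{lemma}\label{le:lower}
For large $j_0$ and every arc of level $j_0$ with $t_0=0$,
\[
\EE\Big[\Phi\prod_{j\ge j_0}Y_j^{4n_j}\Big]\le\EE[U_{j_0}]+Cj_0^{-2}.
\]
\end{lemma}

\begin{proof}
For $H\in[3n_j,4n_j)$ put $X_j^H=Y_j^H\prod_{j_0\le i<j}Y_i^{4n_i}$, and let $X_{j_0-1}^H=1$. The function $X_j^H$ depends only on the jets up to time $H$. If $t$ is in the window of level $j$, then $X_j^H\le X_{j-1}^t$, because $Y_{j-1}^t\ge Y_{j-1}^{4n_{j-1}}$.

Adding $X_j^{t'}$ to the observation as one more coordinate, we obtain \eqref{eq:step} with $X=X_j^{t'}$. Allowing all $j_0\le j$ multiplies the number of tests by at most $j+1$. Put $b_j=\int\EE[X_{j-1}^tV_\iota]\,d\alpha_j(\iota)$, where $t$ is the time of $\iota$. By \eqref{eq:W}, \eqref{eq:step} and \eqref{eq:V},
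\begin{align*}
b_{j+1}&\le\iint\EE[WX_j^{t'}V_{\iota'}]\,d\bt\,d\alpha_{j+1}(\iota')+Cj^{-3}\\
&\le\iint\EE_t[X_{j-1}^t\,w_t^{t'}V_{\iota'}]\,d\alpha_j(\iota)\,d\alpha_{j+1}(\iota')+Cj^{-3}
= b_j+Cj^{-3}.
\end{align*}
The left side of the lemma is at most $b_{j_1+1}$, and $b_{j_0}=\EE[U_{j_0}]$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:curve}}

By \eqref{eq:good} we can fix $j_0$ so large that $\prod_{j\ge j_0}Y_j^{4n_j}=1$ on a set $Z'\subset Z$ with $|Z'|\ge|Z|/2$. We also require that the errors in Lemmas~\ref{le:V}(3) and~\ref{le:lower} add up to less than $|Z|/8$. By Lemma~\ref{le:V}, $U_{j_0}$ is a Lipschitz function of the initial jet, with a constant \emph{independent of $j_1$ and $\Phi$}. So for all large $k$, and all $j_1$ and $\Phi$, its means on the arcs $\sigma_k$ and $\sigma$ differ by at most $|Z|/8$. The two lemmas give
\begin{equation}\label{eq:compare}
\int_0^1\Phi(\sigma_k(y))\,dy\ge\int_{Z'}\Phi(\sigma(y))\,dy-\frac{|Z|}4,
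\end{equation}
where $\Phi$ is evaluated on true orbits of $f$.

Let $S_\mu=(\int\varphi_i\,d\mu)_i$. For $N\ge m\ge1$ and large $j_1$ take
\[
\Phi=\min_{s\in\cT\cap[N,3n_{j_1}]}\big(1-m\|S_s/s-S_\mu\|\big)_+ .
\]
This function is $1$-Lipschitz in the sums. Let $j_1\to\infty$, then $N\to\infty$, then $m\to\infty$. The pointwise limit is the indicator of $B(\mu)$. So \eqref{eq:compare} gives $|\sigma_k^{-1}(B(\mu))|\ge|Z|/4$, which proves (1).

By (1), for all small $w\in\RR^q$, the curve $\pi(\sigma+w)$ meets $B(\mu)$ for a set of parameters of positive measure. By Fubini's theorem $\pi^{-1}(B(\mu))$ has positive volume in $\RR^q$. So $\mu$ is physical.

It remains to prove the Entropy Formula. Let $\mu$ have $k$ positive exponents, counted with multiplicity, and let $\Sigma$ be their sum. Use the tests with $t_0=0$ and $H=4n$ whose observation consists of $Y_j^{4n}$, the first $2j$ coordinates of $S_s$ for $s\in\cT\cap[n,4n]$, and the numbers
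\[
\Xi_i=\min_{3n/2<s\le2n}\frac{\log^+\|\wedge^i(A_{4n-1}\cdots A_s)\|}{4n-s},\qquad1\le i\le d.
\]
Given $\eta>0$, let $u\circ O$ be $Y_j^{4n}$ times a $C/\eta$-Lipschitz cutoff in the other coordinates. The cutoff equals $1$ when $\Xi_k\ge\Sigma-\eta$ and the observed averages $S_s/s$ are $\eta$-close to $S_\mu$. It vanishes unless both conditions hold with $2\eta$.

By \eqref{eq:good}, Oseledets regularity and submultiplicativity of the norm, $\EE[u\circ O]\ge|Z|/2$ for large $j$. By \eqref{eq:W} and \eqref{eq:kick}, some $t$ in the window has $\EE_t[u\circ O]\ge|Z|/(4j)$. Put $N=4n-t-1$ and apply Lemma~\ref{le:smooth}(1) to $x_{t+1}$. For small $\eta$ we obtain a set of points $x$ of volume at least $a^q|Z|/(Cj)=e^{-o(N)}$ on which
\[
\|S_N(x)/N-S_\mu\|\le C\eta\qquad\text{and}\qquad\|\wedge^kDf^N(x)\|\ge e^{(\Sigma-2\eta)N}.
\]
In one of finitely many charts, some coordinate $k$-plane realizes this norm, up to a constant, on a definite fraction of the set. By Fubini's theorem some disk parallel to that plane meets this subset in measure $e^{-o(N)}$. Let $\eta\to0$ slowly as $j\to\infty$. Lemma~\ref{le:entropy}, with $m$ arbitrarily large, gives $h_\mu(f)\ge\Sigma$. By Ruelle's inequality and \cite{LY}, the measure $\mu$ is SRB. \qed

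\section{Physical measures}\label{sec:physical}

Here we prove Theorem~\ref{th:A} for every $f$ satisfying the conclusion of Theorem~\ref{th:curve}. No further perturbation is used.

\subsection{Limit curves}

Fix $\lambda>0$ and $\Gamma>\|Df\|$. Choose an integer $p$ with $e^{p\lambda/2}>2$ and put $g=f^p$. Choose $m$ with $2^{m+1}\ge2\Gamma^p$, at least as large as the integer $r'$ given by Theorem~\ref{th:curve} for $\lambda/2$. Choose $\ep_1\in(0,1)$ such that, whenever the derivatives of orders $1,\dots,m+1$ of a curve are bounded by $\ep_1$, those of its image under $g$ are bounded by $2\Gamma^p\ep_1$. Call such a curve $[0,1]\to M$ \emph{small}.

Let $\cK$ be the set of $C^m$ limits $\sigma$ of small curves such that
\begin{equation}\label{eq:K}
\max_{1\le i\le m}\|(g\circ\sigma)^{(i)}\|_\infty\ge\ep_1,\qquad
\|(g^{-s}\circ\sigma)'\|_\infty\le4\Gamma^pe^{-sp\lambda/2}\quad\text{for all }s\ge0 .
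\end{equation}
It is compact in the $C^m$ topology. We say that a finite measure $\nu$ on $\cK$ is \emph{subordinate} to an $f$-invariant probability $\bar\mu$ if $\int\sigma_*(dy)\,d\nu(\sigma)\le p\bar\mu$.

\begin{lemma}\label{le:typical}
If $\nu$ is subordinate to $\bar\mu$, then $\nu$-almost every $\sigma$ satisfies the hypothesis of Theorem~\ref{th:curve}, with $\lambda/2$, for some ergodic measure $\mu$.
\end{lemma}

\begin{proof}
For $\nu$-almost every $\sigma$ and almost every $y$, the point $\sigma(y)$ is typical for an ergodic measure. By \eqref{eq:K} all backward orbits of points of $\sigma$ are asymptotic, so this measure does not depend on $y$. Also $\sigma$ is not constant, so $\sigma'\ne0$ on a set of positive measure. At a regular point, the backward contraction in \eqref{eq:K} places $\sigma'(y)$ in the sum of the Oseledets spaces with exponent at least $\lambda/2$.
\end{proof}

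Let $\gamma$ be a small curve. We define partitions $\cP_t$ of $[0,1]$ into dyadic intervals, starting with the trivial one. For $I\in\cP_t$, let $\gamma_I$ be $g^t\circ\gamma|I$, affinely reparametrized by $[0,1]$. To obtain $\cP_{t+1}$, cut each $I$ into $2^k$ equal parts, where $k\ge1$ is the least integer for which all the resulting curves are small. Then $2^k\le4\Gamma^p$. If $k\ge2$, then $\gamma_I$ satisfies the first condition in \eqref{eq:K}, because one halving always suffices for the derivative of order $m+1$. Write $I_t(y)$ for the atom of $\cP_t$ containing $y$.

\begin{lemma}\label{le:limit}
There is $c>0$, independent of $\gamma$, with the following property. For almost every $y$ with $\limsup\frac1t\log|(f^t\circ\gamma)'(y)|\ge\lambda$, there is a measure $\nu$ on $\cK$, of mass in $[c,1]$, such that
\begin{enumerate}
\item $\nu$ is subordinate to an accumulation point of the measures $e_N(\gamma(y))$;
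\item every curve in $\supp\nu$ is a $C^m$ limit of curves $\gamma_{I_t(y)}$ with $t\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a Lipschitz function $\varphi$ put $\Delta_t(y)=\varphi(g^t(\gamma(y)))-\int_0^1\varphi\circ\gamma_{I_t(y)}$. On each atom of $\cP_{t+s}$, the function $\Delta_{t+s}$ has mean zero and $\Delta_t$ varies by $O(2^{-s})$. So $\int\Delta_t\Delta_{t+s}=O(2^{-s})$, and $\frac1T\sum_{t<T}\Delta_t\to0$ almost everywhere. Take $y$ for which this holds for a countable dense set of functions $\varphi$.

Since $|I_t(y)|\,|(g^t\circ\gamma)'(y)|\le\ep_1$, there are arbitrarily large $T$ with $|I_T(y)|\le e^{-3p\lambda T/4}$. By Pliss's lemma there is $c>0$, depending only on $\lambda,\Gamma,p$, such that at least $cT$ times $t<T$ satisfy
\[
|I_{t+1}(y)|\le e^{-sp\lambda/2}|I_{t+1-s}(y)|\qquad\text{for }1\le s\le t+1 .
\]
At these times $k\ge2$. So $\gamma_{I_t(y)}$ satisfies the first condition in \eqref{eq:K}. It satisfies the second for $s\le t$, because $\|(g^{-s}\circ\gamma_{I_t(y)})'\|_\infty\le|I_t(y)|/|I_{t-s}(y)|$.

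Give mass $1/T$ to each of these curves, and let $\nu$ be a weak limit along a sequence of such $T$. Then $\nu$ is supported on $\cK$ and satisfies (2). We may assume that $e_{pT}(\gamma(y))\to\bar\mu$. The first paragraph, together with $\frac1T\sum_{t<T}\delta_{g^t(\gamma(y))}\le p\,e_{pT}(\gamma(y))$, shows that $\nu$ is subordinate to $\bar\mu$.
\end{proof}

\subsection{Covering by basins}

Let $\cB$ be the union of the basins of the ergodic physical SRB measures. It is an invariant Borel set, since there are at most countably many physical measures. Suppose that, for some $\lambda>0$, the set $\{\chi>\lambda\}\setminus\cB$ has positive volume. In some chart, one coordinate vector has upper exponent larger than $\lambda$ on a subset of positive volume. By Fubini's theorem there are a small curve $\gamma$ and a set of parameters $y$ of positive measure for which $\gamma(y)\notin\cB$ and Lemma~\ref{le:limit} applies.

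By the Lebesgue density theorem and the invariance of $\cB$, we may choose such a $y$ with $|\gamma_{I_t(y)}^{-1}(\cB)|\to0$. Take $\nu$ from Lemma~\ref{le:limit} and a curve $\sigma\in\supp\nu$ as in Lemma~\ref{le:typical}. By Theorem~\ref{th:curve}(2) the corresponding basin $B(\mu)$ is contained in $\cB$. By Theorem~\ref{th:curve}(1) and Lemma~\ref{le:limit}(2), $|\gamma_{I_t(y)}^{-1}(B(\mu))|$ does not tend to zero. This contradiction proves item (1) of Theorem~\ref{th:A}.

\subsection{Finiteness}

Let $\mu_k$ be a sequence of ergodic SRB measures, each with an exponent larger than $\lambda$. Pesin unstable manifolds of $f$ are $C^\infty$, and one of them contains a set of $\mu_k$-typical points of positive induced volume. The same use of Fubini's theorem, inside this manifold, gives a small curve with a set of parameters of positive measure at which the point lies in $B(\mu_k)$ and the tangent vector has exponent larger than $\lambda$.

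Lemma~\ref{le:limit} then gives a measure $\nu_k$ on $\cK$, of mass at least $c$, subordinate to $\mu_k$. In particular $\nu_k$-almost every curve lies in $B(\mu_k)$ up to a null set of parameters.

Pass to a subsequence with $\nu_k\to\nu$ and $\mu_k\to\bar\mu$. Then $\nu$ is nonzero and subordinate to $\bar\mu$. Take $\sigma\in\supp\nu$ and $\mu$ as in Lemma~\ref{le:typical}. There are curves $\sigma_k\to\sigma$ in $\cK$ with $|\sigma_k^{-1}(B(\mu_k))|=1$. By Theorem~\ref{th:curve}, $\mu$ is physical and $\sigma_k^{-1}(B(\mu))$ has positive measure for large $k$. Hence $\mu_k=\mu$ for large $k$.

Applied to a constant sequence, this proves item (2). It also excludes a sequence of distinct measures, which proves item (3). The proof of Theorem~\ref{th:A} is complete. \qed

\section{Stochastic stability}\label{sec:stability}

\begin{proof}[Proof of Theorem~\ref{th:B}]
By domination, a narrow cone field around $F$ is forward invariant near $\Lambda$ under some iterate of $f$. The volume of the $\dim F$-dimensional planes inside it grows at a uniform exponential rate. So there is $\lambda>0$ with $\chi(x)>\lambda$ for every $x\in U$. In particular every ergodic measure on $\Lambda$ has an exponent larger than $\lambda$.

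By Theorem~\ref{th:A}, $\Lambda$ supports finitely many ergodic SRB measures, they are physical, and their basins cover almost all of $U$. Every point in the basin of a measure supported on $\Lambda$ eventually enters $U$. So $\Lambda$ supports no other physical measure.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:C}]
A Gibbs $u$-state is an invariant probability on $\Lambda$ with absolutely continuous conditional measures along the strong unstable leaves tangent to $F$. These leaves are $C^\infty$ \cite{HPS}. We use two standard facts.
\begin{itemize}
\item Almost every ergodic component of a Gibbs $u$-state is a Gibbs $u$-state \cite[Section 11.2]{BDV}.
\item For random perturbations as in the Introduction, every zero-noise limit of stationary measures supported in $U$ is a Gibbs $u$-state; see \cite{CY,CMY}. The reason is that the stationary measures are absolutely continuous, and the estimates of Pesin--Sinai \cite{PeS} are uniform over compositions of maps $C^2$-close to $f$.
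\end{itemize}

Let $\mu$ be an ergodic Gibbs $u$-state. By Fubini's theorem, some smooth regular curve inside a strong unstable leaf contains a set of $\mu$-typical points of positive length. Its tangent vectors are uniformly expanded. By Theorem~\ref{th:curve}, $\mu$ is physical, so it is one of the finitely many measures of Theorem~\ref{th:B}. The two facts now show that every Gibbs $u$-state, and hence every zero-noise limit, is a convex combination of these measures.
\end{proof}

\end{document}
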